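\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}
\newtheorem{quest}[theorem]{Question}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}

\title{On the FKG inequality and sharp phase transitions for
non-monotonic random-cluster models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random-cluster model on $\Z^d$, $d\ge2$, with any real cluster
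weight $q>1$, perturbed by an arbitrary small finite-range interaction between
the edges. Such a perturbation typically destroys the FKG lattice condition,
on which the known proofs of sharpness for general $q$ rest. We prove the
following.
\begin{itemize}
\item The perturbed measure still satisfies the FKG inequality.
\item It has a single percolation threshold, with exponential decay below it
and a linear lower bound on the percolation probability above it.
\item On $\Z^2$, every small self-dual perturbation has critical point
$\sqrt q/(1+\sqrt q)$.
\end{itemize}
As an application, the ordering transition of the Potts model remains unique
and sharp, in every dimension $d\ge2$, when a small local energy of arbitrary
sign is attached to its domain walls.
\end{abstract}

\section{Introduction}

\subsection{Motivation and results}

A phase transition is called sharp if correlations decay exponentially all the
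way up to the point where long-range order appears. Sharpness was proved for
Bernoulli percolation in \cite{Men,AB} and for the Ising ferromagnet in
\cite{ABF}. For the random-cluster model with $q\ge1$, it is due to Beffara and
Duminil-Copin \cite{BD} on $\Z^2$, and to Duminil-Copin, Raoufi and Tassion
\cite{DRT} in general. See \cite{PV} for a recent extension to real-valued
ferromagnets.

Universality predicts that a small local change of the interaction should not
affect sharpness. The proofs, however, depend on the sign of the interaction.
For the random-cluster model they use the FKG lattice condition, also called
monotonicity, and an arbitrarily small perturbation can violate it
(Example~\ref{ex}). It is then not even clear that percolation at one value of
$p$ implies percolation at all larger values. Our goal is to settle this
stability problem for the random-cluster model.

Let $E_x$ be the edge set of the box $x+\{0,\dots,r\}^d$, and let $\om^x$ be the
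restriction of a configuration $\om$ to $E_x$, translated to $E_0$. An
\emph{interaction} is any function $\Phi:\{0,1\}^{E_0}\to\mathbb R$. We consider
the measures
\begin{equation}\label{model}
\phi(\om)\ \propto\ \Big(\frac p{1-p}\Big)^{|\om|}\,q^{k(\om)}
\exp\Big(\sum_x\Phi(\om^x)\Big),
\end{equation}
where $|\om|$ is the number of open edges and $k(\om)$ is the number of
clusters. Boundary conditions and limit measures are defined in
Subsection~\ref{ss.not}. An interaction $A$ is \emph{attractive} if it is
supermodular, i.e., $A(w\vee w')+A(w\wedge w')\ge A(w)+A(w')$. The main example
is $A=0$, the usual random-cluster model. All norms are supremum norms.

\begin{theorem}\label{t.fkg}
Let $d\ge2$, $r\ge1$, $q>1$, let $A$ be attractive, and let $J\subset(0,1)$ be a
compact interval. There is an $\eps>0$ such that the following holds whenever
$\|\Phi-A\|\le\eps$. On every torus $(\Z/L\Z)^d$ with $L\ge2r+4$, and for every
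$p\in J$, the measure \eqref{model} satisfies
\[
\phi[FG]\ge\phi[F]\,\phi[G]\qquad\text{for all increasing $F$ and $G$.}
\]
Moreover, it is stochastically increasing in $p\in J$.
\end{theorem}

The point is that $\eps$ does not depend on $L$. Our main result is the
following.

\begin{theorem}\label{t.sharp}
Let $d\ge2$, $r\ge1$, $q>1$, and let $A$ be attractive. There are $\eps,c>0$ such
that every $\Phi$ with $\|\Phi-A\|\le\eps$ has a critical point
$p_c=p_c(\Phi)\in(0,1)$ in the following sense.
\begin{itemize}
\item[(i)] For $p<p_c$ there are $C_p,c_p>0$ such that
$\phi^\xi_D(0\lra\partial\Lambda_n)\le C_pe^{-c_pn}$ for every $n$, every finite
edge set $D$ containing the edges of $\Lambda_n=[-n,n]^d$, and every boundary
condition $\xi$.
\item[(ii)] For $p>p_c$, every limit measure satisfies
$\phi(0\lra\infty)\ge c\,(p-p_c)$.
\end{itemize}
\end{theorem}

We give two applications in Section~\ref{s.app}. For $d=2$, let $\om^*$ be the
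dual configuration, moved back to $\Z^2$ by the shift $(\frac12,\frac12)$. The
first application extends the theorem of \cite{BD} to an infinite-dimensional
family of non-monotonic models.

\begin{cor}\label{c.planar}
Let $d=2$ and $q>1$, and let $V$ be any function of finitely many edges. If
$|\lambda|$ is small enough, then the interaction
$\Phi(\om)=\lambda\,(V(\om)+V(\om^*))$ has $p_c=\sqrt q/(1+\sqrt q)$.
\end{cor}

For a colouring $\sigma\in\{1,\dots,q\}^{\Z^d}$, let $\delta_e=1$ if the endpoints
of $e$ have the same colour, and $\delta_e=0$ otherwise. Consider the Hamiltonian
\begin{equation}\label{potts}
-\sum_e\delta_e-\sum_xV(\delta^x).
\end{equation}
Here $V$ is an arbitrary local energy of the domain walls. It may, for instance,
reward corners or make nearby walls repel. Let $\PP^\tau_{\Lambda_n,\beta}$ be the
Gibbs distribution in $\Lambda_n$ at inverse temperature $\beta$, with colouring
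$\tau$ outside.

\begin{theorem}\label{t.potts}
Let $d\ge2$, $r\ge1$ and $q\ge3$ be integers. There are $\eps,c>0$ such that for
every $V$ with $\|V\|\le\eps$ there is a $\beta_c\in(0,\infty)$ with the following
properties.
\begin{itemize}
\item[(i)] For $\beta<\beta_c$, the quantity
$\sup_\tau|\PP^\tau_{\Lambda_n,\beta}(\sigma_0=1)-1/q|$ decays exponentially in
$n$.
\item[(ii)] For $\beta>\beta_c$, there is a Gibbs measure with
$\PP(\sigma_0=1)\ge1/q+c\min\{\beta-\beta_c,1\}$.
\end{itemize}
\end{theorem}

The earlier results we know for interactions of arbitrary sign need an expansion
parameter or a special structure. Expansions apply at very high or very low
temperature (see \cite{YK} for a recent example), and contour methods reach the
transition when $q$ is very large \cite{LMMRS}. Sz\'asz \cite{Sz} proved
correlation inequalities for non-ferromagnetic systems with a particular
symmetry. Much finer information than ours is available for perturbations of the
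planar Ising model, which is exactly solvable; see Giuliani, Greenblatt and
Mastropietro \cite{GGM}, who build on work of Pinson and Spencer, and the recent
preprint \cite{OAI}. Our theorems cover every $q>1$ and $d\ge2$, and use no
information about the unperturbed critical point. They do not determine the
order of the transition, nor do they give uniqueness of the Gibbs measure at
every subcritical parameter.

In Subsection~\ref{ss.hidden} we write \eqref{model} as a mixture of monotonic
measures, by a discrete decoupling of Hubbard--Stratonovich type. The mixing
variables are almost independent, but their correlations may have the wrong
sign. In Section~\ref{s.fkg} we integrate them out one box at a time. Since
$q>1$, all edges of a box have comparable influence on any increasing function,
and this is enough to absorb the wrong signs. Local comparisons of influences go
back to Aizenman and Grimmett \cite{AG} and to Bezuidenhout, Grimmett and Kesten
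\cite{BGK}. In Section~\ref{s.sharp} we adapt the decision tree argument of
\cite{OSSS,DRT} to the mixture.

\subsection{Notation}\label{ss.not}

\noindent\textbf{Graphs.} We work on $\Z^d$ or on a torus of side at least
$2r+4$. For the application to the Potts model we allow every edge to be replaced
by $K\ge1$ parallel edges, and we prove Theorems~\ref{t.fkg} and~\ref{t.sharp} for
every $K$.

A vertex $x$ is called a \emph{cell} when it is used to index the box
$B_x=x+\{0,\dots,r\}^d$. Thus $E_x$ is the set of edges with both endpoints in
$B_x$. Let $\bar E_x$ be the set of edges with at least one endpoint in $B_x$, and
put $m=|E_0|$. Every edge belongs to $N=r(r+1)^{d-1}$ of the sets $E_x$. As
$d\ge2$, the box is $2$-connected, so any two distinct edges of $E_x$ lie on a
common cycle in $E_x$.

For an edge set $D$, let $\partial D$ be the set of vertices incident both to an
edge in $D$ and to an edge outside $D$. Let $D_n$ be the set of edges with both
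endpoints in $\Lambda_n$, and $\partial\Lambda_n=\Lambda_n\setminus\Lambda_{n-1}$.

\medskip
\noindent\textbf{Measures.} We use the parameter $h=\log\frac p{1-p}$. For finite
$D$ and a configuration $\xi$ outside $D$, the measure $\phi_D^\xi$ is given by
\eqref{model} on the configurations that equal $\xi$ outside $D$. Here $|\om|$
counts the open edges of $D$, the sum is over the $x$ with
$E_x\cap D\ne\emptyset$, and $k$ counts the finite clusters that contain an
endpoint of an edge of $D$. A \emph{limit measure} is a weak limit of such
measures, with arbitrary boundary conditions, as $D$ exhausts the lattice, or a
weak limit of torus measures as $L\to\infty$.

A measure is \emph{associated} if increasing functions have nonnegative
covariance, and $\preceq$ denotes stochastic domination. A strictly positive
measure satisfies the \emph{lattice condition} if its logarithm is supermodular.
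It is then associated \cite{FKG}, and so are its conditional measures given some
of the edges. Moreover, the conditional expectation of an increasing function is
increasing in the given edges. The number of clusters is supermodular. See
\cite[Chapters 2 and 3]{Gr} for these facts.

\medskip
\noindent\textbf{Constants.} Fix $H<\infty$ and assume $|h|\le H$ unless stated
otherwise. Positive constants $c,c',M$, and the constants in $O(\cdot)$, depend
only on $d,r,K,q,A,H$. We will choose a small $\eta\in(0,1]$ in terms of these
constants, and then $\eps\in(0,1]$ in terms of $\eta$.

\subsection{A mixture of monotonic measures}\label{ss.hidden}

Write $\Phi=A+U$ and $Q=\{-1,1\}^{E_0}$. Define $\pi:Q\to\mathbb R$ by
\begin{equation}\label{pi}
\sum_{z\in Q}\pi(z)\,e^{\eta\,z\cdot w}=(\cosh\eta)^{|w|}\,e^{U(w)}
\qquad\text{for all }w\in\{0,1\}^{E_0}.
\end{equation}
The matrix of this linear system is a tensor power of
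$\left(\begin{smallmatrix}1&1\\e^{-\eta}&e^{\eta}\end{smallmatrix}\right)$, so it
is invertible. For $U=0$ the solution is $\pi=2^{-m}$. Hence we may choose $\eps$
so that
\begin{equation}\label{pismall}
\|U\|\le\eps\quad\text{implies}\quad\|2^m\pi-1\|\le\eta/2.
\end{equation}
In particular, $\pi$ is positive. Note that it does not depend on $h$.

\begin{defi}\label{d.region}
A \emph{region} is a pair $I=(C,D)$ of a finite set of cells and a finite set of
edges, such that $\bar E_x\subseteq D$ for all $x\in C$. A \emph{boundary
condition} $\zeta$ for $I$ consists of a configuration outside $D$, a partition of
$\partial D$, and a vector $z_x\in[-1,1]^{E_0}$ for each $x\notin C$.
\end{defi}

Boundary conditions are ordered coordinatewise, coarser partitions being larger.
Put $\tilde h=h-N\log\cosh\eta$, and define a probability measure on
$(\om,z)\in\{0,1\}^D\times Q^C$ by
\begin{equation}\label{mu}
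\mu_I^\zeta(\om,z)\ \propto\ q^{k(\om)}
\exp\Big(\tilde h|\om|+\sum_{x:\,E_x\cap D\ne\emptyset}
\big(A(\om^x)+\eta\,z_x\cdot\om^x\big)\Big)\prod_{x\in C}\pi(z_x).
\end{equation}
Here $k$ counts the clusters of the graph spanned by $D$ after each class of the
partition has been identified to a point. The following properties can be read
off from \eqref{mu}.

\begin{itemize}
\item[(M1)] Let $I'\subseteq I$ be a region. Given the variables outside $I'$, the
conditional law is $\mu_{I'}^{\zeta'}$, where $\zeta'$ is an increasing function
of $\zeta$ and of those variables.
\item[(M2)] If $\zeta\le\zeta'$, then $d\mu_I^{\zeta'}/d\mu_I^\zeta$ is a positive
increasing function of $\om$ alone. This follows from the supermodularity of $k$
and $A$.
\item[(M3)] If $C=\emptyset$, then $\mu_I^\zeta$ satisfies the lattice condition.
\item[(M4)] Given all other variables, an edge is open with probability in
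$[c,1-c]$.
\end{itemize}

By \eqref{pi}, the torus measure \eqref{model} is the $\om$-marginal of $\mu_I$,
where $I$ consists of all cells and edges. Likewise, $\phi_D^\xi$ is the
$\om$-marginal of \eqref{mu} with $C=\{x:E_x\cap D\ne\emptyset\}$. This pair
$(C,D)$ is not a region, but (M1) still holds for every region contained in it.

\section{The FKG inequality}\label{s.fkg}

The coordinates of $z_x$ may be negatively correlated, so we do not try to prove
that $\mu_I^\zeta$ is associated. The following asymmetric property is the one
that can be carried through an induction.

\begin{defi}
A measure on pairs $(\om,z)$ has \emph{property (P)} if $\Cov(F,G)\ge0$ whenever
$F$ is an increasing function of $\om$ alone and $G$ is an increasing function of
$(\om,z)$.
\end{defi}

\begin{prop}\label{p.P}
If $\eta$ is small enough and $\|U\|\le\eps$, then $\mu_I^\zeta$ has property (P)
for every region $I$ and every boundary condition $\zeta$.
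\end{prop}

\subsection{Positive results}

We need three lemmas. The first is the only place where we use $q>1$ rather than
$q\ge1$.

\begin{lemma}\label{l.compare}
Suppose that $\mu=\mu_{(C,D)}^\zeta$ has property (P) and that
$\bar E_x\subseteq D$. Then for all $e,f\in E_x$ and every increasing function $F$
of $\om$,
\[
\Cov_\mu(F,\om_e)\ge c\,\Cov_\mu(F,\om_f).
\]
\end{lemma}

\begin{proof}
We may assume $e\ne f$. Let $\mathcal G$ be generated by $z$ and by the edges
outside $\bar E_x\setminus\{f\}$, and put $G=\mu[\om_e\mid\mathcal G]$. By
(M1)--(M3), $G$ is an increasing function of $(\om,z)$. We claim that changing
$\om_f$ from $0$ to $1$ always increases $G$ by at least $c$.

Condition on $z$ and on the edges outside $\bar E_x$, and let $\nu$ be the
resulting law on $\{0,1\}^{\bar E_x}$. It satisfies the lattice condition. If
$\mathcal H$ is generated by the edges of $\bar E_x\setminus\{e,f\}$, then
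$\nu[\om_e\mid\mathcal H]$ and $\nu[\om_f\mid\mathcal H]$ are increasing. Hence
\[
\Cov_\nu(\om_e,\om_f)\ge\nu\big[\Cov_\nu(\om_e,\om_f\mid\mathcal H)\big],
\]
and the conditional covariance is nonnegative everywhere.

Choose a cycle in $E_x$ through $e$ and $f$. By (M4), with probability at least
$c'$ the open edges of $\bar E_x\setminus\{e,f\}$ are exactly the other edges of
this cycle. No vertex of $B_x$ belongs to $\partial\bar E_x$. So on this event the
two arcs of the cycle are different clusters if $e$ and $f$ are both closed, and
form one cluster otherwise. Since $A$ is supermodular, the four conditional
probabilities of $(\om_e,\om_f)$ satisfy
\[
\nu_{11}\nu_{00}\ge q\,\nu_{10}\nu_{01}.
\]
The conditional covariance $\nu_{11}\nu_{00}-\nu_{10}\nu_{01}$ is therefore at
least $(q-1)\nu_{10}\nu_{01}$, which is bounded below by (M4). The increment of
$G$ equals $\Cov_\nu(\om_e,\om_f)/\Var_\nu(\om_f)$, so the claim follows.

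Thus $G-c\,\om_f$ is increasing. By (M3) and then (P),
\[
\Cov_\mu(F,\om_e)=\mu\big[\Cov_\mu(F,\om_e\mid\mathcal G)\big]+\Cov_\mu(F,G)
\ge c\,\Cov_\mu(F,\om_f).\qedhere
\]
\end{proof}

The second lemma couples all nearly uniform laws on $Q$, monotonically in nearly
linear directions. Put $\kappa=1/(m2^m)$, and call a probability vector $P$ on $Q$
\emph{flat} if $\|2^mP-1\|\le\kappa$.

\begin{lemma}\label{l.cube}
There are a random variable $W$ and a map $\Psi$ such that $\Psi(P,W)$ has law $P$
for every flat $P$, and the following holds. If $P$ and $P'$ are flat and
\[
2^m(P'-P)(z)=\sum_ea_ez_e+R(z)\qquad\text{with}\quad\|R\|\le\kappa\min_ea_e,
\]
then $\Psi(P,W)\le\Psi(P',W)$.
\end{lemma}

\begin{proof}
Expand a function of mean zero on $Q$ as $g=\sum_{S\ne\emptyset}\hat g(S)z_S$,
where $z_S=\prod_{e\in S}z_e$. Put
\[
T_eg=\sum_{S\ni e}\frac{\hat g(S)}{|S|}\,z_{S\setminus\{e\}}.
\]
Then $T_eg$ does not depend on $z_e$, and we have $\sum_ez_eT_eg=g$ and
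$\|T_eg\|\le2^m\|g\|$.

Let $W=(Z,e,u)$ be uniform on $Q\times E_0\times[-1,1]$, and let $g=2^mP-1$. Define
$\Psi(P,W)$ to be $Z$ with coordinate $e$ replaced by $+1$ if $u\le mT_eg(Z)$, and
by $-1$ otherwise. Since $\|mT_eg\|\le1$, the output is $z$ with probability
\[
\sum_e\frac1m\cdot\frac2{2^m}\cdot\frac{1+mz_eT_eg(z)}2=P(z).
\]
Passing from $P$ to $P'$ increases $T_eg$ by $a_e+T_eR\ge0$.
\end{proof}

The third lemma describes the effect of a single cell.

\begin{lemma}\label{l.cell}
The following holds if $\eta$ is small enough. Let $\mu=\mu_{(C,D)}^\zeta$ and
$x\in C$. For $z\in[-1,1]^{E_0}$, let $\mu^z$ be the measure on the region
$(C\setminus\{x\},D)$ with boundary condition $\zeta$ and $z_x=z$. Suppose that
$\mu^0$ has property (P), and let $F$ be an increasing function of $\om$.
\begin{itemize}
\item[(a)] Suppose $F>0$. The laws $P$ and $P^F$ of $z_x$ under $\mu$ and under
$F\mu/\mu[F]$ are flat, and $\Psi(P,W)\le\Psi(P^F,W)$.
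\item[(b)] With $\mathbf1=(1,\dots,1)$, we have
$\mu^{\mathbf1}[F]-\mu^{-\mathbf1}[F]\le M\sum_{e\in E_x}\Cov_\mu(F,\om_e)$.
\end{itemize}
\end{lemma}

\begin{proof}
For $e\in E_x$ put $b_e=\Cov_{\mu^0}(F,\om_e)\ge0$, and let $b=\sum_eb_e$.
Lemma~\ref{l.compare} gives $b_e\ge cb$. For any function $g$ of $\om^x$, both
functions $2\|g\|\sum_{e\in E_x}\om_e\pm g$ are increasing. As in Newman
\cite{New}, this gives
\begin{equation}\label{newman}
|\Cov_{\mu^0}(F,g)|\le2\|g\|\,b.
\end{equation}

The density of $\mu^z$ with respect to $\mu^0$ is a function of $\om^x$, namely
\[
\rho_z=\frac{e^{\eta z\cdot\om^x}}{\mu^0[e^{\eta z\cdot\om^x}]}
=1+\eta\,z\cdot\big(\om^x-\mu^0[\om^x]\big)+O(\eta^2).
\]
So \eqref{newman} yields
\begin{equation}\label{linear}
\mu^z[F]-\mu^0[F]=\Cov_{\mu^0}(F,\rho_z)=\eta\sum_eb_ez_e+O(\eta^2b).
\end{equation}
Next, $P(z)\propto\pi(z)\mu^0[e^{\eta z\cdot\om^x}]$, so $2^mP=1+O(\eta)$ by
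\eqref{pismall}. Averaging \eqref{linear} over $P$ gives
$\mu[F]=\mu^0[F]+O(\eta^2b)$.

For (a), note that $P^F(z)=P(z)\mu^z[F]/\mu[F]$. Since $F>0$ and
$\rho_z=1+O(\eta)$, we also have $2^mP^F=1+O(\eta)$. Moreover,
\[
2^m(P^F-P)(z)=\frac\eta{\mu[F]}\Big(\sum_eb_ez_e+O(\eta b)\Big).
\]
As $b_e\ge cb$, Lemma~\ref{l.cube} applies once $\eta$ is small.

For (b), the $\om$-marginal of $\mu$ has density
$\rho=\sum_zP(z)\rho_z=1+O(\eta)$ with respect to that of $\mu^0$. By
\eqref{newman},
\[
\Cov_\mu(F,\om_e)=\Cov_{\mu^0}\big(F,\ \rho\cdot(\om_e-\mu[\om_e])\big)
=b_e+O(\eta b).
\]
For small $\eta$ the sum in (b) is therefore at least $b/2$. The left side of (b)
is $O(b)$ by \eqref{linear}.
\end{proof}

From now on $\eta$ is fixed as in Lemma~\ref{l.cell}, and $\eps$ as in
\eqref{pismall}.

\begin{proof}[Proof of Proposition~\ref{p.P}]
We use induction on $|C|$, for all $D$ and $\zeta$ at once. The case $C=\emptyset$
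is (M3). Otherwise, pick $x\in C$ and use the notation of Lemma~\ref{l.cell}. Every
$\mu^z$ has property (P) by the induction hypothesis. For $F$ and $G$ as in (P),
\begin{equation}\label{total}
\Cov_\mu(F,G)=\mu\big[\Cov_\mu(F,G\mid z_x)\big]+\Cov_\mu\big(F,g(z_x)\big),
\end{equation}
where $g(z)=\mu^z[G(\,\cdot\,,z)]$ and the last argument of $G$ is the value of
$z_x$. The first term is nonnegative.

If $z\le z'$, then $d\mu^{z'}/d\mu^z$ is an increasing function of $\om$. Property
(P) of $\mu^z$ gives
\[
g(z')\ge\mu^{z'}[G(\,\cdot\,,z)]\ge\mu^z[G(\,\cdot\,,z)]=g(z),
\]
so $g$ is increasing. After adding a constant we may assume $F>0$. The second term
of \eqref{total} is then $\mu[F]\,(P^F[g]-P[g])$, which is nonnegative by
Lemma~\ref{l.cell}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.fkg}]
Choose $H$ so that $|h|\le H$ for $p\in J$, and apply Proposition~\ref{p.P} to the
whole torus. Monotonicity follows from
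$\frac d{dh}\phi[F]=\Cov_\phi(F,|\om|)$.
\end{proof}

We record one more consequence of (M2) and Proposition~\ref{p.P}:
\begin{equation}\label{cbc}
\zeta\le\zeta'\quad\text{implies}\quad\mu_I^\zeta\preceq\mu_I^{\zeta'}.
\end{equation}

\subsection{A counterexample}

The next example shows that the measures of Theorem~\ref{t.fkg} need not be
monotonic, and that the theorem is false for $q=1$.

\begin{exa}\label{ex}
Let $e$ and $f$ be consecutive collinear edges, and let $\Phi=-\eps\,\om_e\om_f$
with any $\eps>0$. On large tori, \eqref{model} violates the lattice condition for
every $q\ge1$, and it is not associated for $q=1$.
\end{exa}

\begin{proof}
Given that all other edges are closed, the conditional law of $(\om_e,\om_f)$
satisfies $\nu_{11}\nu_{00}=e^{-\eps}\nu_{10}\nu_{01}$. This violates the lattice
condition. For $q=1$, the edges on the line through $e$ and $f$ are independent of
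the rest. As $L\to\infty$ they converge to a stationary two-state Markov chain
whose transition matrix has negative determinant. Hence $\Cov(\om_e,\om_f)<0$ for
large $L$.
\end{proof}

\section{Sharpness of the phase transition}\label{s.sharp}

The inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS} was extended
to monotonic measures in \cite[Theorem 1.1]{DRT}. Our measures are not monotonic,
but they can be sampled monotonically, provided that each cell is revealed in one
step and before the edges around it. We first show that this suffices for the
interpolation argument of \cite{DRT}. We then construct the extremal
infinite-volume measures and prove Theorem~\ref{t.sharp}.

\subsection{Decision trees}

Let $\mu=\mu_{(C,D)}^\zeta$. We call the elements of $C\cup D$ \emph{indices}. For
an edge put $X_e=Y_e=\om_e$. For a cell put $X_x=z_x$ and
$Y_x=\sum_{e\in E_x}\om_e$.

An ordering $i_1,\dots,i_s$ of all indices is \emph{admissible} if each $x\in C$
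precedes all edges of $\bar E_x$. The indices left after any initial segment then
form a region. A \emph{decision tree} for $F$ produces an admissible ordering,
choosing $i_j$ as a function of $X_{i_1},\dots,X_{i_{j-1}}$, together with a
stopping time $\tau$ such that the first $\tau$ values determine $F$. Let
$\delta_i$ be the probability that $i\in\{i_1,\dots,i_\tau\}$.

\begin{prop}\label{p.osss}
If $F$ is the indicator of an increasing event for $\om$, then every decision tree
for $F$ satisfies
\[
\Var_\mu(F)\le M\sum_i\delta_i\,\Cov_\mu(F,Y_i).
\]
\end{prop}

\begin{proof}
A \emph{label} consists of a copy of the variable $W$ of Lemma~\ref{l.cube} and an
independent uniform variable in $[0,1]$. Given an admissible ordering and a
sequence of labels, we generate the values one at a time, each from its
conditional law given the earlier ones. For a cell we use $\Psi$. An edge is
declared open if the uniform variable is at most its conditional probability of
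being open. This procedure has two properties.

\begin{itemize}
\item[(S1)] For a fixed ordering and a fixed label, the value generated at a step
is increasing in the earlier values. For an edge this follows from (M1) and
\eqref{cbc}. For a cell it follows from (M1), (M2) and Lemma~\ref{l.cell}(a).
\item[(S2)] Suppose that the ordering is random, but the $j$th label is always
independent of the collection formed by $i_1,\dots,i_j$ and the earlier labels.
Then the output has law $\mu$. Indeed, the $\mu$-conditional probability of any
fixed outcome, given the values generated so far, is a martingale. The same holds
for conditional laws, if we start from prescribed values on an initial segment.
\end{itemize}

Take independent labels $W_1,\dots,W_s,W_1',\dots,W_s'$. Run the decision tree with
the labels $W_l$. This defines an output $X$, an ordering $(i_l)$ and a time
$\tau$. Both $i_l$ and the event $\{l\le\tau\}$ are determined by
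$W_1,\dots,W_{l-1}$.

For $0\le j\le s$, let $X^j$ be generated in this same ordering, using at step $l$
the label $W_l$ if $j<l\le\tau$, and $W_l'$ otherwise. Then $F(X^0)=F(X)$. By (S2),
$X^s$ has law $\mu$ and is independent of $X$. Also, $X^j=X^{j-1}$ if $j>\tau$.
Therefore
\begin{equation}\label{telescope}
2\Var_\mu(F)=\E|F(X^0)-F(X^s)|
\le\sum_{j=1}^s\E\big[|F(X^j)-F(X^{j-1})|\,\mathbf1_{j\le\tau}\big].
\end{equation}

Let $X^{j,+}$ and $X^{j,-}$ be generated like $X^j$, except that the value at step
$j$ is set to be maximal or minimal, respectively. The runs $X^j$ and $X^{j-1}$ use
the same labels at all steps other than $j$. By (S1), both lie between $X^{j,-}$
and $X^{j,+}$.

Condition on $W_l$ and $W'_l$ for $l<j$. Write $i=i_j$ and
$S=\{i_1,\dots,i_{j-1}\}$, and let $y$ be the common restriction of these runs to
$S$. The labels used after step $j$ satisfy the hypothesis of (S2). So the
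conditional expectation of $|F(X^j)-F(X^{j-1})|$ is at most
\begin{multline*}
\mu[F\mid X_S=y,\ X_i=\max]-\mu[F\mid X_S=y,\ X_i=\min]\\
\le M\,\Cov_\mu(F,Y_i\mid X_S=y).
\end{multline*}
The inequality is Lemma~\ref{l.cell}(b) for a cell, and follows from (M4) for an
edge.

Given only $W_1,\dots,W_{j-1}$, the vector $y$ has the $\mu$-law of $X_S$. The
function $\mu[Y_i\mid X_S]$ is increasing by (M1) and \eqref{cbc}. Hence property
(P) gives
\[
\mu\big[\Cov_\mu(F,Y_i\mid X_S)\big]
=\Cov_\mu(F,Y_i)-\Cov_\mu\big(F,\mu[Y_i\mid X_S]\big)\le\Cov_\mu(F,Y_i).
\]
The $j$th term of \eqref{telescope} is thus at most
$M\sum_i\PP(i_j=i,\ j\le\tau)\Cov_\mu(F,Y_i)$. Summing over $j$ finishes the proof.
\end{proof}

\subsection{The extremal measures}

Let $I_n=(C_n,D_n)$, where $C_n=\{x:\bar E_x\subseteq D_n\}$. Let $\mu_n^+$ and
$\mu_n^-$ be the measures on $I_n$ with the largest and the smallest boundary
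condition. By (M1) and \eqref{cbc},
\begin{equation}\label{sandwich}
\mu_n^-\preceq\nu\preceq\mu_n^+\qquad\text{on the edges of }D_n
\end{equation}
whenever $\nu$ is some $\mu_I^\zeta$ with $I\supseteq I_n$, some $\phi_D^\xi$ with
$D\supseteq D_n$, or the measure on a large torus. This remains true if $\nu$ is
conditioned on edges outside $D_n$, and for translates of $I_n$.

It follows that the $\om$-marginals of $\mu_n^\pm$ converge monotonically to
translation-invariant measures $\phi_h^\pm$, and that every limit measure lies
between $\phi_h^-$ and $\phi_h^+$. By Proposition~\ref{p.P}, both measures are
associated and stochastically increasing in $h$. The next lemma is the usual
convexity argument, as in \cite[Chapter 4]{Gr}.

\begin{lemma}\label{l.unique}
We have $\phi_h^-=\phi_h^+$ for all but countably many $h\in[-H,H]$.
\end{lemma}

\begin{proof}
Let $Z_n^\pm$ be the normalising constants in \eqref{mu}, and put
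$f_n^\pm(h)=|D_n|^{-1}\log Z_n^\pm$. These functions are convex, $1$-Lipschitz and
uniformly bounded on $[-H,H]$. The two boundary conditions change each weight by a
factor $e^{O(n^{d-1})}$, so $f_n^+-f_n^-=O(1/n)$. Along a subsequence, both
sequences converge to the same convex function $f$.

At every interior point where $f$ is differentiable, both derivatives converge to
$f'$. On the other hand, by \eqref{sandwich},
\[
(f_n^+-f_n^-)'(h)\ge\frac1{|D_n|}\sum_{e\in D_n}
\big(\phi_h^+[\om_e]-\phi_h^-[\om_e]\big).
\]
By translation invariance, the ordered measures $\phi_h^-\preceq\phi_h^+$ have the
same one-edge marginals at such a point. Hence they are equal.
\end{proof}

\subsection{The critical point}

We use the following statement, which is \cite[Lemma 3.1]{DRT} after a shift of the
parameter.

\begin{lemma}[\cite{DRT}]\label{l.drt}
Let $(f_n)_{n\ge0}$ be a convergent, uniformly bounded sequence of nonnegative,
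increasing, differentiable functions on $[-H,H]$. Suppose that
$f_n'\ge nf_n/\sum_{l<n}f_l$ for all $n\ge1$. Then there is an $h_c\in[-H,H]$ such
that $f_n(h)$ decays exponentially in $n$ for $h<h_c$, and
$\lim_nf_n(h)\ge h-h_c$ for $h>h_c$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t.sharp}]
For every real $h$, under both \eqref{model} and \eqref{mu}, the conditional
log-odds of an edge differ from $h$ by at most a constant that does not depend on
$h$ or $H$. So there is an $H_0$, independent of $H$, with the following
properties. For $h\le-H_0$, all these measures are dominated by a Bernoulli
percolation with exponential decay. For $h\ge H_0$, they dominate a Bernoulli
percolation in which $0\lra\infty$ has probability at least $1/2$. Take any
$H\ge H_0+1$. It remains to treat $|h|\le H$.

Put $\theta_0=1$ and $\theta_n(h)=\mu_{2n}^+(0\lra\partial\Lambda_n)$. By
\eqref{sandwich}, $\theta_n$ decreases to $\phi_h^+(0\lra\infty)$. Fix $n\ge1$, let
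$\mu=\mu_{2n}^+$, and let $F$ be the indicator of $\{0\lra\partial\Lambda_n\}$.

For $1\le k\le n$, consider the following decision tree. As long as possible, pick
an unrevealed edge $e\in D_n$ with an endpoint that lies in $\partial\Lambda_k$ or
is joined to it by revealed open edges. Reveal all unrevealed cells $x\in C_{2n}$
with $e\in\bar E_x$, and then reveal $e$. When there is no such edge, stop, and
complete the ordering with the remaining cells followed by the remaining edges.
The ordering is admissible. The tree determines $F$, because every path from $0$
to $\partial\Lambda_n$ meets $\partial\Lambda_k$.

An index is revealed only if one of a bounded number of vertices $u\in\Lambda_n$
near it is connected to $\partial\Lambda_k$. Put
$l=\lfloor|k-\|u\|_\infty|/2\rfloor\le n/2$. Then $u+I_{2l}\subseteq I_{2n}$, so
\eqref{sandwich} gives $\mu(u\lra\partial\Lambda_k)\le\theta_l$. For fixed $u$, each
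value of $l$ arises from at most four values of $k$. Hence the average of
$\delta_i$ over $k$ is $O(n^{-1}\sum_{l<n}\theta_l)$, uniformly in $i$.

We also have
\[
\sum_i\Cov_\mu(F,Y_i)\le(N+1)\sum_{e\in D_{2n}}\Cov_\mu(F,\om_e)=(N+1)\,\theta_n',
\]
and $1-\theta_n\ge c'$ by (M4). Averaging Proposition~\ref{p.osss} over $k$
therefore gives
\[
\theta_n'\ \ge\ c\,\frac n{\sum_{l<n}\theta_l}\,\theta_n.
\]
Apply Lemma~\ref{l.drt} to $f_n=\theta_n/c$. The resulting $h_c$ lies in
$[-H_0,H_0]$. Let $p_c\in(0,1)$ be the corresponding value of $p$.

For $h<h_c$, \eqref{sandwich} gives
\begin{equation}\label{decay}
\phi_D^\xi(0\lra\partial\Lambda_n)\le\mu_n^+(0\lra\partial\Lambda_n)
\le\theta_{\lfloor n/2\rfloor},
\end{equation}
which proves (i). For $h>h_c$, take $h'\in(h_c,h)$ outside the countable set of
Lemma~\ref{l.unique}. Every limit measure $\phi$ at $h$ dominates
$\phi_{h'}^-=\phi_{h'}^+$, so $\phi(0\lra\infty)\ge c(h'-h_c)$. Letting
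$h'\uparrow h$ and using $dh/dp\ge4$ proves (ii).
\end{proof}

\begin{cor}\label{c.lip}
If $\Phi$ and $\Phi'$ are both within $\eps$ of $A$, then
$|h_c(\Phi)-h_c(\Phi')|\le2N\|\Phi-\Phi'\|$.
\end{cor}

\begin{proof}
Let $h_c(\Phi)<h<H$ and $h'=h+2N\|\Phi-\Phi'\|$. On a torus, the measure with
parameters $(h',\Phi')$ has an increasing density with respect to the one with
parameters $(h,\Phi)$. By Theorem~\ref{t.fkg}, the first dominates the second. So
some limit measure for $(h',\Phi')$ percolates, and $h'\ge h_c(\Phi')$. Let
$h\downarrow h_c(\Phi)$, and then exchange $\Phi$ and $\Phi'$.
\end{proof}

\section{On self-dual models and Potts models}\label{s.app}

In this section $A=0$. For the planar result we follow the route of \cite{DRT},
which needs both sharpness and the FKG inequality. It uses a theorem of Sheffield
\cite{Sh}, in the form of \cite[Theorem 1.5]{DRT}: there is no
translation-invariant associated measure on $\Z^2$ under which $\om$ and $\om^*$
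each have exactly one infinite cluster almost surely.

\begin{proof}[Proof of Corollary~\ref{c.planar}]
Choose $r$ so that a translate of $\Phi$ depends only on $E_0$. Put
$h^*=\log q-h$, and take $H>\log q$ as well as $H\ge H_0+1$. The map
$\om\mapsto\om^*$ commutes with translations, and its square is a translation. So
it preserves the sum of the translates of $\Phi$. By Euler's formula, it maps the
measure on $D_n$ at $h$ with all outside edges open to the measure on the dual edge
set at $h^*$ with all outside edges closed.

Suppose that $h_c\ne\frac12\log q$. By Lemma~\ref{l.unique}, there is an $h$ close to
$\frac12\log q$ such that $h$ and $h^*$ lie strictly on the same side of $h_c$, and
the limit measure is unique at both. Call these measures $\phi_h$ and
$\phi_{h^*}$. They are dual to each other, translation-invariant and associated.
They are mixing by the conditional form of \eqref{sandwich}.

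If $h,h^*<h_c$, then primal and dual connection probabilities both decay
exponentially. This is impossible, since every rectangle has a primal horizontal
crossing or a dual vertical crossing.

If $h,h^*>h_c$, then $\om$ and $\om^*$ both percolate, almost surely by ergodicity.
Both measures have finite energy, so the infinite clusters are unique \cite{BK}.
This contradicts Sheffield's theorem. Hence $p_c/(1-p_c)=\sqrt q$.
\end{proof}

For the Potts model we use a version of the Edwards--Sokal coupling \cite{ES}. The
resulting interaction depends on $\beta$, so we need Corollary~\ref{c.lip} to see
that the critical surface is crossed only once.

\begin{proof}[Proof of Theorem~\ref{t.potts}]
Let $\mathsf E$ be the set of lattice edges of $B_0$, and identify configurations on
$\mathsf E$ with subsets. Define $w_\beta$ by M\"obius inversion from
\begin{equation}\label{mobius}
\sum_{T\subseteq S}w_\beta(T)=\exp\big(\beta|S|/N+\beta V(S)\big),
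\qquad S\subseteq\mathsf E.
\end{equation}
Take $K=N$, and give each cell its own copy of each lattice edge of its box, in a
translation-invariant way. These sets of copies $\mathsf E_x\subseteq E_x$ partition
the edges of the multigraph. By \eqref{mobius}, the Boltzmann weight of
\eqref{potts} is
\begin{equation}\label{es}
\sum_\om\ \prod_xw_\beta(\om\cap\mathsf E_x)\ \prod_{e:\,\om_e=1}\delta_e.
\end{equation}
If $w_\beta>0$, this defines a joint law of $(\sigma,\om)$. Given $\om$, the clusters
that do not meet the boundary have independent uniform colours.

We first dispose of extreme temperatures. Assume $\|V\|\le1/(4N)$. There is a
$\beta_0>0$ such that the conclusion of (i) holds for $\beta\le\beta_0$, by
Dobrushin's criterion \cite[Chapter 8]{Ge} and the symmetry between colours. As
$\beta\to\infty$, the top term dominates the inversion formula, so
\[
w_\beta(S)=(1+o(1))\exp\big(\beta|S|/N+\beta V(S)\big)
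\]
uniformly in $V$. Thus $w_\beta>0$, and opening an edge multiplies $w_\beta$ by at
least $\frac12e^{\beta/(2N)}$. With boundary colour $1$, the configuration $\om$ then
dominates a Bernoulli percolation with parameter close to $1$. So there is a
$\beta_1$ such that for $\beta\ge\beta_1$ some Gibbs measure has
$\PP(\sigma_0=1)\ge3/4$.

Put $h(\beta)=\log(e^{\beta/N}-1)$. After enlarging $[\beta_0,\beta_1]$, we may assume
$h(\beta_0)<-H_0$ and $h(\beta_1)>H_0$. Choose $H\ge H_0+1$ with $|h(\beta)|\le H$ on
this interval. For $V=0$ we have $w_\beta(S)=e^{h(\beta)|S|}$. Hence, for small $V$
and $\beta\in[\beta_0,\beta_1]$,
\[
w_\beta(S)=e^{h(\beta)|S|+\Phi_\beta(S)},\qquad
\|\Phi_\beta\|+\|\partial_\beta\Phi_\beta\|=O(\|V\|).
\]
We regard $\Phi_\beta$ as an interaction that depends only on $\mathsf E_0$. By
Corollary~\ref{c.lip}, if $\|V\|$ is small enough, then
$h(\beta)-h_c(\Phi_\beta)$ is continuous and increases at a rate bounded below. It
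is negative at $\beta_0$ and positive at $\beta_1$. Let $\beta_c$ be its unique zero.

Let $\beta_0\le\beta<\beta_c$. Adjoin the variables $z$ to \eqref{es} by means of
\eqref{pi}. Condition on the colours outside $\Lambda_{n-1}$, and on the edges and
cells outside $I_n$. The law of the remaining $(\om,z)$ is some
$\mu_{I_n}^\zeta$, with $\partial\Lambda_n$ as a single class, conditioned on the
event that no open path in $D_n$ joins boundary vertices of different colours. This
event is decreasing. By Proposition~\ref{p.P} and \eqref{cbc}, the probability of
$0\lra\partial\Lambda_n$ is at most $\mu_n^+(0\lra\partial\Lambda_n)$, which is
exponentially small by \eqref{decay}. On the complementary event $\sigma_0$ is
uniform. This proves (i).

Let $\beta_c<\beta\le\beta_1$. Sample $\om$ from $\mu_n^+$, give colour $1$ to the
clusters meeting $\partial\Lambda_n$, and colour the others independently and
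uniformly. Then
\[
\PP(\sigma_0=1)-\tfrac1q=\big(1-\tfrac1q\big)\,\mu_n^+(0\lra\partial\Lambda_n)
\ge c\,(\beta-\beta_c).
\]
Sum out $z$ using \eqref{pi}, and then $\om$ using \eqref{mobius}. Since the sets
$\mathsf E_x$ are disjoint, the weight of $\sigma$ is a product of local factors,
one for each cell. Except within a bounded distance of $\partial\Lambda_n$, these
are the Boltzmann factors of \eqref{potts}. So every subsequential limit as
$n\to\infty$ is a Gibbs measure. This proves (ii).
\end{proof}

Our results leave room for countably many parameters at which the density of open
edges jumps although the percolation behaviour does not change.

\begin{quest}
For small $\Phi$, is the limit measure unique at every $p\ne p_c$?
\end{quest}

For $q\ge3$, whether two non-adjacent vertices have the same colour is not a
function of the variables $\delta_e$. Hence Theorem~\ref{t.potts} does not cover all
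colour-symmetric perturbations.

\begin{quest}
Is the transition of the Potts model with $q\ge3$ still sharp after adding a weak
antiferromagnetic coupling between second neighbours?
\end{quest}

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and D. J. Barsky. Sharpness of the phase transition in
percolation models. \emph{Comm. Math. Phys.} 108 (1987).

\bibitem{ABF} M. Aizenman, D. J. Barsky and R. Fern\'andez. The phase transition in
a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).

\bibitem{AG} M. Aizenman and G. Grimmett. Strict monotonicity for critical points in
percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).

\bibitem{BD} V. Beffara and H. Duminil-Copin. The self-dual point of the
two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory
Related Fields} 153 (2012).

\bibitem{BGK} C. E. Bezuidenhout, G. R. Grimmett and H. Kesten. Strict inequality for
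critical values of Potts models and random-cluster processes. \emph{Comm. Math.
Phys.} 158 (1993).

\bibitem{BK} R. M. Burton and M. Keane. Density and uniqueness in percolation.
\emph{Comm. Math. Phys.} 121 (1989).

\bibitem{DRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Sharp phase transition for
the random-cluster and Potts models via decision trees. \emph{Ann. of Math.} 189
(2019). arXiv:1705.03104.

\bibitem{ES} R. G. Edwards and A. D. Sokal. Generalization of the
Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm.
\emph{Phys. Rev. D} 38 (1988).

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre. Correlation inequalities
on some partially ordered sets. \emph{Comm. Math. Phys.} 22 (1971).

\bibitem{Ge} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions.} De Gruyter,
1988.

\bibitem{GGM} A. Giuliani, R. L. Greenblatt and V. Mastropietro. The scaling limit of
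the energy correlations in non integrable Ising models. \emph{J. Math. Phys.} 53
(2012). arXiv:1204.4040.

\bibitem{Gr} G. Grimmett. \emph{The Random-Cluster Model.} Springer, 2006.

\bibitem{LMMRS} L. Laanait, A. Messager, S. Miracle-Sol\'e, J. Ruiz and S. Shlosman.
Interfaces in the Potts model I: Pirogov--Sinai theory of the Fortuin--Kasteleyn
representation. \emph{Comm. Math. Phys.} 140 (1991).

\bibitem{Men} M. V. Menshikov. Coincidence of critical points in percolation
problems. \emph{Dokl. Akad. Nauk SSSR} 288 (1986).

\bibitem{New} C. M. Newman. Normal fluctuations and the FKG inequalities.
\emph{Comm. Math. Phys.} 74 (1980).

\bibitem{OSSS} R. O'Donnell, M. Saks, O. Schramm and R. Servedio. Every decision tree
has an influential variable. \emph{Proc. 46th FOCS}, 2005.

\bibitem{OAI} OpenAI. Conformal universality of bulk Ising correlations under weak
interactions. Preprint, github.com/openai/math, September 2026.

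\bibitem{PV} C. Panagiotis and W. Veitch. Subcritical sharpness for real-valued spin
models. arXiv:2605.31344.

\bibitem{Sh} S. Sheffield. \emph{Random Surfaces.} Ast\'erisque 304, 2005.

\bibitem{Sz} D. Sz\'asz. Correlation inequalities for non-purely-ferromagnetic
systems. \emph{J. Stat. Phys.} 19 (1978).

\bibitem{YK} C. Yin and V. Khemani. Fast mixing and thermal phases from strong decay
of correlations. arXiv:2611.17433.

\end{thebibliography}
\end{document}
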